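\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Zh}{\hat{\mathbf{Z}}}
\newcommand{\SL}{SL(2,\mathbf{Z})}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\begin{center}
\textbf{Norton's Refined Generalised Moonshine from Abelian Orbifolds\\ of the Moonshine Module}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the orbifold trace functions of the Moonshine Module for an arbitrary pair of commuting Monster elements. Carnahan has shown that each is constant or a hauptmodul. We prove the two refinements of this statement conjectured by Norton. The functions can be normalised so that the constants in their modular transformations are $24$th roots of unity, and so that after a rational translation all their Fourier coefficients lie in a compositum of quadratic fields. We also describe every fixing group explicitly in terms of twisted ground states, and show that a conjugate of it contains some $\Gamma_0(N)$. The argument includes a short derivation of the genus zero property from Monstrous Moonshine. Uniqueness of the Moonshine Module is not assumed.
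\end{abstract}

\section{Introduction}

The Monster group $\M$ is the automorphism group of the Moonshine Module $V$ \cite{FLM}. Conway and Norton \cite{CN} conjectured, and Borcherds \cite{B} proved, that the graded trace of each element of $\M$ is a hauptmodul. A commuting pair $g,h\in\M$ likewise determines a Generalised Moonshine Function (GMF), the graded trace of a lift of $h$ on the $g$-twisted sector of $V$. Norton \cite{N1} conjectured that every GMF is constant or a hauptmodul.

Following \cite{T2}, Ivanov and Tuite \cite{IT1} studied GMFs through their poles and residues in the orbifold of $V$ by $\langle g,h\rangle$. Assuming the uniqueness of $V$ and certain properties of orbifolds, they found the fixing group of every rational GMF with $g$ Fricke of prime order $p\leq 7$ and $h$ of order $pk$, for $k=1$ or $k$ prime. Some irrational cases appear in \cite{IT2}. H\"ohn \cite{H} treated the class $2A$, and Carnahan \cite{C1,C2,C4} proved the conjecture for all pairs using Borcherds--Kac--Moody algebras.

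On the basis of computations, Norton \cite{N2} proposed two refinements, which are listed as open in \cite[Section 1.1]{C4}. The first is that the constants relating GMFs under modular transformations are $24$th roots of unity. The second is that, after a translation of $\tau$ by a rational number, each coefficient of a GMF generates a field whose Galois group has exponent at most $2$. Towards the first, Carnahan \cite{C5} showed that the constants are roots of unity for non-constant GMFs. The number $24$ is also what one expects from Johnson-Freyd's work on the moonshine anomaly \cite{JF1,JF2} and the proposed description of the constants by a $3$-cocycle \cite{GPV}. We know of no general result towards the second. In this paper we prove both refinements for all commuting pairs, including anomalous pairs, non-Fricke twists and constant GMFs (Theorem \ref{main}).

In Section 2 we state the results that we use from Monstrous Moonshine and orbifold theory. We then remove all phase ambiguities by replacing $\langle g,h\rangle$ with $\Z^2$.

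In Section 3 we carry out the analysis of poles and residues for every commuting pair. This gives the fixing group explicitly, and with it a short new proof of the genus zero property. The tool is the equivariant Hecke operators of Ganter \cite{G} and Carnahan \cite{C1}; see also \cite{T3}. Carnahan obtains the Hecke identities from twisted denominator formulas, whereas we obtain them by comparing poles. We then use the Leech lattice to control a GMF at the cusps where it is finite.

In Section 4 we state and prove the main theorem. Galois conjugation of $V$ produces a cocycle, twisted by the square of the cyclotomic character as in \cite{JF2}. The main step is to show that this cocycle is a coboundary. We end with two consequences for questions arising in \cite{IT1}. Appendix A recalls Faber polynomials and Siegel functions.

\section{Abelian Orbifolds of the Moonshine Module}

We write $e(x)=\exp(2\pi ix)$ and $q=e(\tau)$, and $o(u)$ for the order of $u$. The ring $\Zh=\prod_l\Z_l$ of profinite integers acts on every torsion abelian group. We regard the group $\Z_l^\times$ of $l$-adic units as the subgroup of $\Zh^\times$ whose other components are $1$. For $s\in\Zh^\times$, let $\sigma_s$ be the automorphism of $\Q^{ab}$ raising each root of unity to the power $s$. It acts on $q$-expansions through their coefficients.

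Let $\K$ be the field fixed by every $\sigma_{s^2}$. It is the compositum of all quadratic fields, and the roots of unity in $\K$ are exactly the $24$th roots of unity.

\subsection{Thompson Series}

The Moonshine Module $V$ is a holomorphic, $C_2$-cofinite Vertex Operator Algebra (VOA) of CFT type, with central charge $24$ and $V_1=0$. It has a form over $\Q$ preserved by $\M$ \cite{FLM,C6}. For $u\in\M$ let $T_u(\tau)=\Tr_V(uq^{L_0-1})=q^{-1}+O(q)$. We use the following facts \cite{CN,B}.

(i) $T_u$ has integer coefficients, so $T_{u^s}=T_u$ for $s\in\Zh^\times$.

(ii) Either $T_u(-1/\tau)=T_u(\tau/N_u)$ for a positive integer $N_u$, and $u$ is called \emph{Fricke}, or $T_u(-1/\tau)$ is bounded as $\tau\to i\infty$, and $u$ is called \emph{non-Fricke}. We have $N_u=1$ only for $u=1$.

(iii) If $\Phi^u_n$ is the $n$th Faber polynomial of $T_u$, then
\begin{equation}\label{rep}
\sum_{ad=n}\ \sum_{0\leq b<d}T_{u^a}\Big(\frac{a\tau+b}{d}\Big)=\Phi_n^u(T_u(\tau)).
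\end{equation}

\subsection{Twisted Sectors and the Fusion Group}

For each $u\in\M$ there is a unique irreducible $u$-twisted module $V(u)$. Its character is a multiple of $T_u(-1/\tau)$ \cite{DLM}, so its weights are positive for $u\neq1$. The weights lie in one coset of $\frac1{o(u)}\Z$, and $u$ is called \emph{anomalous} if this coset is not the trivial one.

Each $h\in C_\M(u)$ has a \emph{lift}, that is, an invertible operator $\hat h$ on $V(u)$ with $\hat hY(v,\cdot)\hat h^{-1}=Y(hv,\cdot)$. It is unique up to a scalar. We use the convention in which $e(L_0)$ is a lift of $u$. The GMF of a commuting pair $g,h$ is
\[
Z(g,h;\tau)=\Tr_{V(g)}\big(\hat h\,q^{L_0-1}\big).
\]

Let $A=\langle g,h\rangle$ and $\hat A=\mathrm{Hom}(A,\Q/\Z)$. The fixed point VOA $V^A$ is simple, rational, $C_2$-cofinite, self-contragredient and of CFT type \cite{Mi,CM}. Its irreducible modules, without repetition, are the multiplicity spaces of the irreducible projective representations of $A$ in the sectors $V(u)$, $u\in A$. Such a module is a simple current exactly when the projective representation is one dimensional \cite{DRX,DJX}. The eigenspaces $V^\chi\subset V$ for $\chi\in\hat A$ are simple currents and fuse according to $\hat A$.

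\begin{lem}
Every irreducible $V^A$-module is a simple current. These modules $V^x$ form a group $D$ of order $|A|^2$. The map $x\mapsto\bar x$ defined by $V^x\subset V(\bar x)$ is a homomorphism of $D$ onto $A$ with kernel $\hat A$.
\end{lem}

\textbf{Proof.} Let $D$ be the group of simple currents. The monodromy of $V^\chi$ with a module inside $V(u)$ is $e(\chi(u))$, and monodromy is multiplicative under fusion. Hence $x\mapsto\bar x$ is a homomorphism on $D$, with kernel $\hat A$. The lifts of $A$ to $V(g)$ commute, because $e(L_0)$ commutes with $\hat h$. So $g$ lies in the image, and likewise $h$. Thus $|D|=|A|^2$. Each of the $|A|$ sectors contributes at most $|A|$ irreducible modules, so there are no others. $\qed$

\smallskip
Let $f_x=\Tr_{V^x}q^{L_0-1}$, and let $Q(x)\in\Q/\Z$ be the class of the weights of $V^x$. By \cite[Section 3]{EMS}, $Q$ is a quadratic form on $D$ with non-degenerate bilinear form $b$, and
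\begin{equation}\label{weil}
f_x(\tau+1)=e(Q(x))f_x(\tau),\qquad f_x(-1/\tau)=\frac1{|A|}\sum_{y\in D}e(-b(x,y))f_y(\tau).
\end{equation}
We have $Q(\chi)=0$ and $b(x,\chi)=\chi(\bar x)$ for $\chi\in\hat A$. If $I\subset D$ is a subgroup with $Q(I)=0$ and $I^\perp=I$, then $\bigoplus_{x\in I}V^x$ is an $I$-graded holomorphic, $C_2$-cofinite VOA of CFT type \cite[Theorem 4.2]{EMS}.

\subsection{Liftings without Phase Multipliers}

By a \emph{lifting} we mean the following data:
\begin{itemize}
\item a homomorphism $\pi:\Z^2\to A$, not necessarily onto;
\item a homomorphism $\xi:\Z^2\to D$ with $\overline{\xi\lambda}=\pi\lambda$;
\item a bilinear map $B:\Z^2\times\Z^2\to\Q/\Z$ with $B(\lambda,\lambda)=Q(\xi\lambda)$.
\end{itemize}
Every $\pi$ extends to a lifting, since $\Z^2$ is free and $B$ need not be symmetric. If $\bar x=\pi\lambda$, write $x=\xi\lambda+\chi$ with $\chi\in\hat A$ and put
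\[
\theta(x;\lambda,\nu)=B(\lambda,\nu)+\chi(\pi\nu).
\]
This is additive in the pair $(x,\lambda)$ and additive in $\nu$. For $\bar x=\pi\lambda$ and $\bar y=\pi\nu$,
\begin{equation}\label{theta}
\theta(x;\lambda,\lambda)=Q(x),\qquad \theta(x;\lambda,\nu)+\theta(y;\nu,\lambda)=b(x,y).
\end{equation}
Let $\rho_\lambda(\nu)$ act on each $V^x\subset V(\pi\lambda)$ by the scalar $e(\theta(x;\lambda,\nu))$. It is a lift of $\pi\nu$ of finite order, and $\rho_\lambda(\lambda)=e(L_0)$. For the matrix $X=(\lambda,\nu)$ with columns $\lambda,\nu$ define
\[
Z_X(\tau)=\Tr_{V(\pi\lambda)}\big(\rho_\lambda(\nu)q^{L_0-1}\big)=\sum_{\bar x=\pi\lambda}e(\theta(x;\lambda,\nu))f_x(\tau).
\]
We write $Z$ for $Z_X$ when $X$ is the identity matrix $(e_1,e_2)$. It is a GMF of the pair $\pi e_1,\pi e_2$. Note also that $Z_{(0,\nu)}=T_{\pi\nu}$.

Choose $L\geq1$ with $LD=0$ and $LB=0$. All of the above depends only on $\lambda,\nu$ modulo $L$, so we may allow their entries to lie in $\Zh$.

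\begin{lem}
For $\gamma\in\SL$ and $s\in\Zh^\times$,
\begin{equation}\label{cov}
Z_X(\gamma\tau)=Z_{X\gamma}(\tau),\qquad \sigma_sZ_{(\lambda,\nu)}=Z_{(\lambda,s\nu)}.
\end{equation}
In particular each $Z_X$ is $\Gamma(L)$ invariant, and $V(u)$ has character $T_u(-1/\tau)$.
\end{lem}

\textbf{Proof.} The second formula holds because $f_x$ has integer coefficients. By (\ref{weil}) and (\ref{theta}), $Z_{(\lambda,\nu)}(\tau+1)=Z_{(\lambda,\lambda+\nu)}(\tau)$. Also
\[
Z_{(\lambda,\nu)}(-1/\tau)=\sum_{y}f_y(\tau)\,\frac1{|A|}\sum_{\bar x=\pi\lambda}e\big(\theta(x;\lambda,\nu)-b(x,y)\big).
\]
Replacing $x$ by $x+\chi$ multiplies a term of the inner sum by $e(\chi(\pi\nu)-\chi(\bar y))$. So that sum vanishes unless $\bar y=\pi\nu$, in which case each term is $e(-\theta(y;\nu,\lambda))$. The total is $Z_{(\nu,-\lambda)}(\tau)$. $\qed$

\smallskip
We will modify liftings in two ways. Replacing $B$ by $B+\beta\det$, with $\beta\in\Q/\Z$, multiplies $Z_X$ by $e(\beta\det X)$. Pulling back $\pi,\xi,B$ along an integer matrix $Y$ replaces $Z_X$ by $Z_{YX}$.

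\section{The Genus Zero Property for All GMFs}

We fix a lifting throughout this section.

\subsection{Hecke Operators}

For $n\geq1$ put
\[
H_nZ_X(\tau)=\sum_\alpha Z_{nX\alpha^{-1}}(\alpha\tau),
\]
where $\alpha$ runs over the integer matrices of determinant $n$ modulo left multiplication by $\SL$. By (\ref{cov}) this is well defined, and the substitution $\alpha\mapsto\alpha\gamma$ gives
\begin{equation}\label{hcov}
H_nZ_X(\gamma\tau)=H_nZ_{X\gamma}(\tau).
\end{equation}
Hence $H_nZ_X$ is $\Gamma(L)$ invariant. For $d\geq1$ and $j\in\Q$ let
\[
W_{d,j}(\lambda)=\{v\in V(\pi(d\lambda)):\ L_0v=(1+dj)v,\ \ \rho_{d\lambda}(\lambda)v=e(j)v\}.
\]
The representative $\alpha=\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$ contributes $Z_{(d\lambda,\,a\nu-b\lambda)}((a\tau+b)/d)$. Since $\rho_{d\lambda}(\lambda)^d=e(L_0)$, the sum over $b$ modulo $d$ projects onto the spaces $W_{d,j}(\lambda)$. Thus
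\begin{equation}\label{hexp}
H_nZ_X=\sum_{ad=n}d\sum_j\Tr\big(\rho_{d\lambda}(\nu)^a\,\big|\,W_{d,j}(\lambda)\big)\,q^{aj}.
\end{equation}
The next lemma corresponds to the description of the roots of Carnahan's Lie algebras \cite{C2,C4}.

\begin{lem}\label{vanish}
Let $u=\pi\lambda$. If $u$ is non-Fricke then $W_{d,j}(\lambda)=0$ for $j<0$. If $u$ is Fricke then $W_{d,j}(\lambda)=0$ for $j\leq0$, apart from the one dimensional space $W_{1,-1/N_u}(\lambda)$.
\end{lem}

\textbf{Proof.} Equation (\ref{rep}) says that $H_nZ_{(0,\lambda)}=\Phi^u_n(T_u)$. By (\ref{hcov}) and (\ref{hexp}),
\[
\sum_{ad=n}d\sum_j\dim W_{d,j}(\lambda)\,q^{aj}=H_nZ_{(\lambda,0)}=\Phi^u_n(T_u(-1/\tau)).
\]
For $u$ non-Fricke the right side has no negative powers of $q$. For $u$ Fricke it is $q^{-n/N_u}$ plus positive powers, and the first term is accounted for by the ground state of $V(u)$. Every term on the left has a non-negative coefficient, so the lemma follows. $\qed$

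\subsection{The Fixing Group}

Call $X=(\lambda,\nu)\in\SL$ Fricke or non-Fricke according as $\pi\lambda$ is. For Fricke $X$, put $N_X=N_{\pi\lambda}$, and let $\phi_X$ be the root of unity by which $\rho_\lambda(\nu)$ acts on the ground state of $V(\pi\lambda)$. These are the residues studied in \cite{IT1}. Let $\mathcal S$ be the set of M\"obius transformations
\begin{equation}\label{S}
z\mapsto X\big(N_X(z+k)\big),\qquad X\in\SL\text{ Fricke},\quad k\in\Q,\quad e(k)=\phi_X.
\end{equation}

\begin{thm}\label{genus}
If $\mathcal S$ is empty then $Z$ is constant. Otherwise there is a single series $F(x)=x+\sum_{k\geq1}a_kx^{-k}$, with Faber polynomials $\Phi_n$, such that
\begin{equation}\label{F}
Z_X=F\big(\phi_Xq^{-1/N_X}\big)\quad\text{for every Fricke }X\in\SL,
\end{equation}
and $H_nZ=\Phi_n(Z)$ for all $n$. In this case $Z$ is a hauptmodul. Its fixing group is $\Gamma=\mathcal Sw_0^{-1}$ for any $w_0\in\mathcal S$.
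\end{thm}

\textbf{Proof.} The expansion of $Z$ at the cusp $X\infty$ is $Z_X$. For non-Fricke $X$, both $Z_X$ and $H_nZ_X$ are bounded at $i\infty$ by Lemma \ref{vanish}. This proves the first assertion.

For Fricke $X$ put $x=\phi_Xq^{-1/N_X}$. The character of $V(\pi\lambda)$ is $T_{\pi\lambda}(\tau/N_X)$, so we can write
\[
Z_X=x+\sum_{k\geq1}a_k(X)x^{-k}.
\]
By (\ref{hexp}) and Lemma \ref{vanish}, $H_nZ_X-x^n$ contains only positive powers of $q$. Fix a Fricke $X_0$ and define $F$ by $a_k=a_k(X_0)$.

Let $n\geq2$, and suppose that $a_k(X)=a_k$ for all Fricke $X$ and all $k<n-1$. Since $\Phi_n$ is monic of degree $n$,
\[
\Phi_n(Z_X)=x^n+n\big(a_{n-1}(X)-a_{n-1}\big)+O(x^{-1}).
\]
Therefore the holomorphic, $\Gamma(L)$ invariant function $\Phi_n(Z)-H_nZ$ is bounded at every cusp, and so is constant. Its value at a Fricke cusp $X\infty$ is $n(a_{n-1}(X)-a_{n-1})$, which is zero for $X=X_0$. Hence $H_nZ=\Phi_n(Z)$, and $a_{n-1}(X)=a_{n-1}$ for all Fricke $X$. Induction on $n$ proves (\ref{F}).

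Put $t(z)=F(e(-z))$. Then (\ref{F}) says that $Z\circ w=t$ for every $w\in\mathcal S$. So $\mathcal Sw_0^{-1}$ lies in the group $\Gamma\subset PSL(2,\mathbf R)$ fixing $Z$. The group $\Gamma$ is discrete because $Z$ is not constant. It therefore contains the image of $\Gamma(L)$ with finite index, and has the same cusps.

If $\delta\in\Gamma$ then $Z$ has a pole at $\delta w_0\infty$, so this cusp is $w\infty$ for some $w\in\mathcal S$. The affine map $w^{-1}\delta w_0$ fixes $t=e(-z)+\cdots$, so it is an integer translation. Thus $\delta w_0\in\mathcal S$. It follows that $Z$ has just one pole on the compactified quotient by $\Gamma$, and that $e(z)$ is a local parameter there. The pole is simple, so $Z$ is a hauptmodul. $\qed$

\smallskip
For non-Fricke $X$ let $c_X$ be the constant term of $Z_X$. If $Z$ is not constant, the constant term of (\ref{hexp}) is $\Phi_n(c_X)$. Then (\ref{faber}) gives
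\begin{equation}\label{prod}
t(z)-c_X=e(-z)\prod_{m\geq1}\det\big(1-e(mz)\rho_{m\lambda}(\nu)\,\big|\,W_{m,0}(\lambda)\big).
\end{equation}

\subsection{Non-Fricke Cusps and the Leech Lattice}

Tuite \cite{T1} conjectured, and Carnahan \cite{C5} proved, that the non-Fricke cyclic orbifolds of $V$ are the Leech lattice VOA $V_\Lambda$. We need a version which keeps track of $A$.

Put $d_x=\dim V^x_1$. Fix $\lambda\in\Z^2$, and let $u=\pi\lambda$ have order $n$. Consider the group
\[
\Pi=\{(m,x)\in\Z\times D:\ \bar x=u^m,\ \theta(x;m\lambda,\lambda)=0\}
\]
and its image $I$ in $D$. Then $W_{m,0}(\lambda)=\bigoplus_{(m,x)\in\Pi}V^x_1$.

Let $k$ be the order of $nB(\lambda,\lambda)$ in $\Q/\Z$. Since $n\xi\lambda\in\hat A$, we have $n^2B(\lambda,\lambda)=0$, so $k\mid n$. An integer $m$ occurs in $\Pi$ exactly when $mB(\lambda,\lambda)\in\frac1n\Z/\Z$, that is, when $k\mid m$. By (\ref{theta}),
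\begin{equation}\label{shift}
\theta(0;n\lambda,\lambda)=-nB(\lambda,\lambda).
\end{equation}
So the kernel of $\Pi\to I$ is generated by $(N,0)$, where $N=nk$. Hence $a(x)=m/N$ defines a homomorphism $a:I\to\Q/\Z$. If $a(x)=0$ then $V^x\subset V$, and so $d_x=0$.

\begin{lem}\label{leech}
We have $\sum_{x\in I}d_x\leq24$, and $d_{sx}=d_x$ for all $x\in I$ and $s\in\Zh^\times$.
\end{lem}

\textbf{Proof.} For $(m,x)\in\Pi$ we have $Q(x)=m\theta(x;m\lambda,\lambda)=0$. Let $y\in I^\perp$. It is orthogonal to every $\chi\in\hat A$ with $\chi(u)=0$, so $\bar y=u^j$ for some $j$. Pairing $y$ with an element $(k,x)\in\Pi$ and using (\ref{theta}) gives $k\theta(y;j\lambda,\lambda)=0$. By (\ref{shift}), adding $n$ to $j$ changes $\theta(y;j\lambda,\lambda)$ by an element of order $k$. We can therefore choose $j$ with $(j,y)\in\Pi$. Thus $I^\perp=I$, and $U=\bigoplus_{x\in I}V^x$ is a holomorphic VOA of central charge $24$.

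By \cite{DM}, either $U_1=0$, or $U\simeq V_\Lambda$, or $U_1$ is a non-zero semisimple Lie algebra. The automorphism acting on $V^x$ by $e(a(x))$ fixes no non-zero vector of $U_1$. This excludes the last case, since a finite order automorphism of a non-zero semisimple Lie algebra has non-zero fixed vectors \cite{BM}.

Automorphisms of $V_\Lambda$ act on its weight one space $\Lambda\otimes\C$ through isometries of $\Lambda$ \cite{DN}. So the representation of the character group of $I$ on $U_1$ is defined over $\Q$. Its Galois conjugate characters $x$ and $sx$ thus have equal multiplicity. $\qed$

\smallskip
Let $E(\lambda,\nu)$ be the multiset of eigenvalues of $\rho_\lambda(\nu)$ on $V(u)_1$. If $\bar x=u$ then either $Q(x)=0$ and $x\in I$, or $Q(x)\neq0$ and $d_x=d_{sx}=0$. As $\theta(sx;s\lambda,\nu)=s\theta(x;\lambda,\nu)$, the lemma gives
\begin{equation}\label{E}
E(s\lambda,\nu)=E(\lambda,\nu)^s=E(\lambda,s\nu),\qquad \varphi(n)\dim V(u)_1\leq24,
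\end{equation}
where $\varphi$ is Euler's function.

\begin{lem}\label{lead}
Suppose that $Z$ is not constant and that $X=(\lambda,\nu)\in\SL$ is non-Fricke. Then the leading coefficient of $Z_X-c_X$ is $\zeta\sqrt r$, where $\zeta$ is a root of unity and $r$ is a positive integer whose prime factors divide $n=o(\pi\lambda)$.
\end{lem}

\textbf{Proof.} Let $\theta_1\in\Q$ represent $\theta(0;N\lambda,\nu)$. Then
\[
a'(x)=\theta(x;m\lambda,\nu)-m\theta_1/N,\qquad (m,x)\in\Pi,
\]
defines a homomorphism $a':I\to\Q/\Z$. With $z'=Nz+\theta_1$, formula (\ref{prod}) becomes
\[
t(z)-c_X=e(-z)\prod_{x\in I}\ \prod_{0<j\in a(x)+\Z}\big(1-e(jz'+a'(x))\big)^{d_x}.
\]
Put $\alpha(x)=(a(x),a'(x))$. We have $d_{-x}=d_x$, and $a(x)\neq0$ whenever $d_x\neq0$. So, in terms of the Siegel functions of Appendix A,
\[
(t(z)-c_X)^2=\zeta_1\,e(\mu z')\prod_{x\in I,\ d_x\neq0}g_{\alpha(x)}(z')^{d_x}
\]
for a root of unity $\zeta_1$ and some $\mu\in\Q$. As functions of $z'$, the left side and a power of the product are invariant under a subgroup of finite index in $\SL$. Hence $\mu=0$.

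Now $Z_X(\tau)=t(z)$ with $z=w_0^{-1}X\tau$. We can write the corresponding $z'$ as $\gamma(b_1\tau+b_2)$, with $\gamma\in\SL$, $b_1,b_2\in\Q$ and $b_1>0$. By (\ref{siegel}), the leading coefficient of $(Z_X-c_X)^2$ is a root of unity times
\[
R=\prod_x\big(1-e(a''(x))\big)^{d_x},
\]
where $x$ runs over the elements of $I$ with $d_x\neq0$ for which $\alpha(x)\gamma$ has the form $(0,a''(x))$. By Lemma \ref{leech}, $R$ is fixed by every $\sigma_s$, so it is a non-zero rational integer.

If a prime $l$ divides $R$, then one of the $a''(x)$ has $l$-power order. The same then holds for $\alpha(x)$, and so for $a(x)\neq0$. Thus $l\mid N$, and so $l\mid n$. Take $r=|R|$. $\qed$

\section{The Phases and Coefficient Fields of GMFs}

We can now state the main result. Parts (ii) and (iii) are Norton's refinements.

\begin{thm}\label{main}
Lifts of finite order can be chosen for all commuting pairs $g,h\in\M$ so that the following hold.
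\begin{description}
\item[(i)] $Z(g,h;\tau)$ is invariant under simultaneous conjugation of $g$ and $h$. Moreover $Z(1,h;\tau)=T_h(\tau)$, and $Z(g,1;\tau)$ is the character of $V(g)$.
\item[(ii)] For each $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL$ there is a constant $\zeta$ with $\zeta^{24}=1$ such that
\[
Z\Big(g,h;\frac{a\tau+b}{c\tau+d}\Big)=\zeta\,Z(g^ah^c,g^bh^d;\tau).
\]
\item[(iii)] For each pair there is $k\in\Q$ such that every Fourier coefficient of $Z(g,h;\tau+k)$ lies in $\K$.
\item[(iv)] If no $g^ah^c$ with $(a,c)=1$ is Fricke, then $Z(g,h;\tau)$ is constant. Otherwise it is a hauptmodul for the group of Theorem \ref{genus}, and its finite values at cusps lie in $\K$. It then equals $t(w^{-1}\tau)$ for some $w\in GL^+(2,\Q)$, where $t=q^{-1}+O(q)$ has coefficients in $\K$ and is invariant under some $\Gamma_0(N)$.
\end{description}
\end{thm}

\subsection{Galois Conjugation of the Moonshine Module}

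\begin{lem}\label{galois}
Fix a lifting. For each $s\in\Zh^\times$ there are an automorphism $\kappa$ of $D$ and an element $\varepsilon_s\in\Q/\Z$ such that $f_{\kappa x}=f_x$, $\overline{\kappa x}=\bar x^s$ and
\begin{equation}\label{kappa}
\theta(\kappa x;s\lambda,s\nu)=\theta(x;\lambda,\nu)+\varepsilon_s\det(\lambda,\nu).
\end{equation}
Consequently
\begin{equation}\label{scalar}
Z_{sX}=e(\varepsilon_s\det X)\,Z_X\quad\text{for all }X.
\end{equation}
\end{lem}

\textbf{Proof.} Extend $\sigma_{1/s}$ to an automorphism $\sigma$ of $\C$. Through the rational form, $\sigma$ acts semilinearly on $V$ and commutes with $\M$. Each $V^A$-module has a conjugate module, related to it by a $\sigma$-semilinear bijection $J$ with $JY(v,\cdot)=Y(\sigma v,\cdot)J$.

All weights are rational, and the axioms for intertwining operators have rational coefficients. So conjugation preserves characters and fusion rules. It therefore induces an automorphism $\kappa$ of $D$ preserving $f_x$, $Q$ and $b$. On $\hat A$ we have $\kappa\chi=\chi/s$, and then $b(\kappa x,\kappa\chi)=b(x,\chi)$ gives $\overline{\kappa x}=\bar x^s$.

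Hence $\kappa\xi\lambda=s\xi\lambda+\eta_\lambda$, where $\eta_\lambda\in\hat A$ is additive in $\lambda$. We find
\[
\theta(\kappa x;s\lambda,s\nu)-\theta(x;\lambda,\nu)=(s^2-1)B(\lambda,\nu)+s\,\eta_\lambda(\pi\nu).
\]
This is independent of $x$ and bilinear in $\lambda,\nu$. For $\nu=\lambda$ it equals $Q(\kappa x)-Q(x)=0$, so it is a multiple of $\det(\lambda,\nu)$. $\qed$

\smallskip
Suppose that $Z\neq0$. Then (\ref{scalar}) determines $\varepsilon_s$, which depends only on $s$ modulo $L$ and satisfies
\begin{equation}\label{cocycle}
\varepsilon_{ss'}=s'^2\varepsilon_s+\varepsilon_{s'},\qquad\varepsilon_{-1}=0.
\end{equation}
Replacing $B$ by $B+\beta\det$ adds $(s^2-1)\beta$ to $\varepsilon_s$. Not every solution of (\ref{cocycle}) can be removed in this way, as a cubic character modulo $7$ shows. The next theorem excludes such solutions.

\begin{thm}\label{key}
Suppose that $Z\neq0$. If $l$ is prime and $s\in\Z_l^\times$, then $\varepsilon_s$ has $l$-power order.
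\end{thm}

We prove this separately for non-constant and constant $Z$. Both cases use the following observation. If $s\in\Z_l^\times$ and $l\nmid o(\pi\lambda)$, then $\pi(s\lambda)=\pi\lambda$ and
\begin{equation}\label{lpart}
\theta(x;s\lambda,\nu)-\theta(x;\lambda,\nu)=\theta(0;(s-1)\lambda,\nu).
\end{equation}
The right side is independent of $x$. It has $l$-power order because $s-1$ has no component at primes other than $l$.

\subsection{Case A: Non-Constant GMFs}

Pulling back the lifting along $Y$ multiplies $\varepsilon_s$ by $\det Y$. Taking $Y\in\SL$, we may assume that $\pi e_1$ is Fricke.

Let $l^k$ be the largest power of $l$ dividing $|A|$, and let $Z'_X$ denote the functions for the pullback along $\diag(1,l^k)$. The first basis vector is still Fricke, so $Z'$ is not constant. Take
\[
X=(\lambda,\nu)=\begin{pmatrix}l^k&-1\\1&0\end{pmatrix}.
\]
In the new lifting $\lambda$ maps to $\pi(e_1+e_2)^{l^k}$, whose order is prime to $l$. By (\ref{scalar}), (\ref{lpart}) and (\ref{cov}),
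\begin{equation}\label{caseA}
e(l^k\varepsilon_s)Z'_X=Z'_{(s\lambda,s\nu)}=\omega Z'_{(\lambda,s\nu)}=\omega\,\sigma_sZ'_X,
\end{equation}
where $\omega$ is a root of unity of $l$-power order.

The first non-constant term of $Z'_X$ has coefficient $C=\zeta\sqrt r$, with $\zeta$ a root of unity and $l\nmid r$. For Fricke $X$ this holds with $r=1$, and otherwise it is Lemma \ref{lead}. Now $\sigma_s(\zeta)/\zeta=\zeta^{s-1}$ has $l$-power order. The sign $\sigma_s(\sqrt r)/\sqrt r$ is $1$ if $l$ is odd, since $\sqrt r\in\Q(e(1/4r))$. So $\sigma_s(C)/C$ has $l$-power order for every $l$. By (\ref{caseA}) the same is true of $l^k\varepsilon_s$, and hence of $\varepsilon_s$. $\qed$

\subsection{Case B: Constant GMFs}

Let $Z=c\neq0$, so that every $X\in\SL$ is non-Fricke with $Z_X=c$. Choose $X=(\lambda,\nu)\in\SL$ such that the order $n$ of $u=\pi\lambda$ is the exponent of $\pi(\Z^2)$. The multiset $E=E(\lambda,\nu)$ has sum $c$ and has $d=\dim V(u)_1>0$ elements. The ratios of its elements are $n$th roots of unity. By (\ref{E}) and (\ref{kappa}),
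\begin{equation}\label{caseB}
E^{s^2}=e(\varepsilon_s)E,\qquad \sigma_{s^2}(c)=e(\varepsilon_s)\,c.
\end{equation}
Suppose that $\varepsilon_s$ has a non-zero $p$-component $\varepsilon_s^{(p)}$ for some $s\in\Z_l^\times$ and some prime $p\neq l$. We derive three constraints.

(a) Raising to the power $s^2$ does not alter $p$-components. So the multiset of $p$-components of $E$ is stable under multiplication by $e(\varepsilon^{(p)}_s)\neq1$. Hence $p\mid n$ and $p\mid d$.

(b) If $l\nmid n$, all elements of $E$ have the same $l$-component, and then $\sigma_{s^2}(c)/c$ has $l$-power order. Hence $l\mid n$.

(c) By (\ref{cocycle}), $s\mapsto\varepsilon^{(p)}_s$ is a homomorphism on $\Z_l^\times$. By (\ref{caseB}) it vanishes on the element of order $2$. Hence $2p\mid l-1$.

From (\ref{E}) we now get $2p^2(p-1)\leq\varphi(n)d\leq24$, so $p=2$. Then $l\equiv1$ mod $4$, $2l\mid n$ and $\varphi(n)\leq12$. This leaves $n=10,20,26,30$.

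Let $m$ be the odd part of $n$ and put $v=u^m$. Then $v$ is an involution unless $n=20$. The non-Fricke classes of order $20$ are $20+4$ and $20|2+5$ \cite{CN}. The second is anomalous, so its twisted sector has no vectors of weight one. Fifth powers of elements of the first lie in the Fricke class $4+$. Thus $v$ is either Fricke or an involution.

For $\bar x=v$ put $\theta_x=\theta(x;m\lambda,\nu)$. Since $v^s=v$, the map $\kappa$ permutes these $x$. By (\ref{kappa}) and (\ref{lpart}),
\begin{equation}\label{contra}
(\theta_{\kappa x}-\theta_x)^{(2)}=m\,\varepsilon_s^{(2)}\neq0.
\end{equation}
If $v$ is Fricke, exactly one of these $f_x$ has a pole at $q=0$. That $x$ is fixed by $\kappa$, contradicting (\ref{contra}).

Suppose that $v$ is an involution. The conjugate of $V(v)$ by $\sigma$ is again an irreducible $v$-twisted module. So there is a $\sigma$-semilinear bijection $J$ of $V(v)$ intertwining the vertex operators as in Lemma \ref{galois}, and $JV^x=V^{\kappa x}$. Conjugation by $J$ sends each lift of an element of $C_\M(v)$ to a scalar multiple of itself. Therefore $J$ commutes with all commutators of lifts.

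The group $C_\M(v)$ is $2.\mathrm B$ or $2^{1+24}_+.\mathrm{Co}_1$, and is perfect \cite{ATLAS}. Hence some multiple $\zeta\rho_{m\lambda}(\nu)$ is a product of commutators of lifts, and commutes with $J$. It has determinant $1$ on each weight space, so $\zeta$ is a root of unity. Its eigenvalue on $V^x$ is $\mu=\zeta e(\theta_x)$, so its eigenvalue on $V^{\kappa x}$ is $\sigma(\mu)$. Thus $e(\theta_{\kappa x}-\theta_x)=\sigma(\mu)/\mu$ has $l$-power order. This contradicts (\ref{contra}), and Theorem \ref{key} is proved. $\qed$

\subsection{Proof of the Main Theorem}

Call a lifting \emph{normalised} if $Z_{sX}=Z_X$ for all $s\in\Zh^\times$ and all $X$.

\begin{cor}
If $Z\neq0$, the lifting becomes normalised when $B$ is replaced by $B+\beta\det$ for a suitable $\beta\in\Q/\Z$.
\end{cor}

\textbf{Proof.} For odd $l$ let $s_l$ be a topological generator of $\Z_l^\times$, and let $s_2=5\in\Z_2^\times$. By Theorem \ref{key} there is $\beta_l$ of $l$-power order with $(s_l^2-1)\beta_l=-\varepsilon_{s_l}$. We may take $\beta_l=0$ for $l\nmid L$. With $\beta=\sum_l\beta_l$, the new $\varepsilon$ vanishes at every $s_l$ and at $-1\in\Zh^\times$. These elements generate $\Zh^\times$ topologically, so $\varepsilon=0$ by (\ref{cocycle}). $\qed$

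\smallskip
Parts (iii) and (iv) of Theorem \ref{main} are trivial for a GMF which vanishes. So take a normalised lifting with $Z\neq0$. By (\ref{cov}),
\begin{equation}\label{square}
\sigma_{s^2}Z_X=Z_{(\lambda,s^2\nu)}=Z_{(\lambda/s,\,s\nu)}=Z_{X\delta_s},
\end{equation}
where $\delta_s\in\SL$ is congruent to $\diag(1/s,s)$ modulo $L$. We first treat the functions $Z_X$ for $X\in\SL$.

\smallskip
\textbf{Phases.} Suppose that $Z_X=\zeta Z_{X'}$ with $X,X'\in\SL$ and $\zeta\in\C^\times$. Then $Z\circ\gamma=\zeta Z$ for $\gamma=XX'^{-1}$. A power of $\gamma$ lies in $\Gamma(L)$, so $\zeta$ is a root of unity. Composing with $\delta_s$ gives $Z_{X\delta_s}=\zeta Z_{X'\delta_s}$, while (\ref{square}) gives $Z_{X\delta_s}=\sigma_{s^2}(\zeta)Z_{X'\delta_s}$. Hence $\zeta\in\K$, and $\zeta^{24}=1$.

\smallskip
\textbf{Coefficients.} If $Z$ is constant, it lies in $\K$ by (\ref{square}). Suppose that $Z$ is not constant.

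If $X$ is Fricke then so is $X\delta_s$, with $N_{X\delta_s}=N_X$. Comparing (\ref{F}) with (\ref{square}) gives
\begin{equation}\label{phi}
\phi_{X\delta_s}=\phi_X^{s^2},\qquad\sigma_{s^2}F=F.
\end{equation}
So $F$ has coefficients in $\K$, as does $Z_X(\tau+N_Xk)=F(q^{-1/N_X})$, where $e(k)=\phi_X$.

Now let $X$ be non-Fricke. By (\ref{E}), $E(\lambda/s,s\nu)=E(\lambda,\nu)$. So $c_{X\delta_s}=c_X$, and $c_X\in\K$ by (\ref{square}). The hauptmodul $Z$ takes the same value at $X\infty$ and $X\delta_s\infty$, so these cusps are $\Gamma$ equivalent. Since $\Gamma$ consists of rational transformations,
\[
(\sigma_{s^2}Z_X)(\tau)=Z_{X\delta_s}(\tau)=Z_X(b_1\tau+b_2),\qquad b_1,b_2\in\Q.
\]
Both sides have the same exponents of $q$, so $b_1=1$.

Let $\ell\in\Q$ be the width of this cusp for $\Gamma$. Then $Z_X=c_X+Cq^{1/\ell}+\cdots$ is a power series in $q^{1/\ell}$, and $C\neq0$ because $Z$ is a hauptmodul. By Lemma \ref{lead} we can choose $k\in\Q$ so that $G(\tau)=Z_X(\tau+k)$ has coefficient $\sqrt r\in\K$ at $q^{1/\ell}$. Then $\sigma_{s^2}G$ is a translate of $G$ with the same coefficient at $q^{1/\ell}$. The translation therefore lies in $\ell\Z$, so $\sigma_{s^2}G=G$. Thus $G$ has coefficients in $\K$.

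\smallskip
\textbf{Invariance under $\Gamma_0$.} Fix a Fricke $X$, put $N=N_X$, and choose $k\in\Q$ with $e(k)=\phi_X$. Write $P_k(z)=N(z+k)$, so that $t=Z_X\circ P_k$. The function $t$ is invariant under a congruence subgroup and under $z\mapsto z+1$. Hence it is invariant under $\Gamma_1(L')$ for some $L'$, which we take divisible by $L$, by $N$ and by the denominator of $k$.

Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL$ with $b\equiv c\equiv0$ mod $L'^2$. Here $a$ can be any unit modulo $L'$. By (\ref{phi}), $\phi_{X\gamma}=e(d^2k)$, so $t=Z_X\circ\gamma\circ P_{d^2k}$. Thus $t$ is fixed by
\[
P_k^{-1}\gamma P_{d^2k}=\begin{pmatrix}a-kcN&\ kbcd+b/N-k^2d^2cN\\ cN&d+kd^2cN\end{pmatrix}.
\]
This matrix lies in $\Gamma_0(L')$, and its first entry is congruent to $a$ modulo $L'$. These matrices and $\Gamma_1(L')$ generate $\Gamma_0(L')$.

\smallskip
\textbf{The choice of lifts.} The group $\M\times\SL$ acts on commuting pairs. In each orbit choose a pair and a lifting which sends $e_1,e_2$ to it, normalised if $Z\neq0$. For each conjugacy class of pairs in the orbit, choose $X=(\lambda,\nu)\in\SL$ with $(\pi\lambda,\pi\nu)$ in that class, and assign $Z_X$ to the whole class. Different choices of $X$ give proportional functions, as lifts are unique up to scalars. The result on phases now gives (ii).

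If the orbit contains a pair $(1,h)$, use that pair and take $\xi e_1=0$ and $B(e_1,\cdot)=B(\cdot,e_1)=0$. Then $Z=T_h$, and the lifting is normalised because $T_{h^s}=T_h$. Any pair $(1,v)$ or $(v,1)$ in this orbit has $T_v=T_h$. Its function is therefore a $24$th root of unity times $T_v(\tau)$ or $T_v(-1/\tau)$ respectively. Removing these roots of unity gives (i) and preserves (ii).

A normalised lifting remains normalised under pullback along $X\in\SL$, and under adding $\beta\det$ with $24\beta=0$. So each non-zero assigned function is the function $Z$ of a normalised lifting. Parts (iii) and (iv) follow from the above and Theorem \ref{genus}. $\qed$

\smallskip
\textbf{Note.} The field $\K$ cannot be replaced by $\Q$. One GMF for the Harada--Norton group has the coefficient $(3-5\sqrt5)/2$ \cite{IT2}, and no root of unity makes this rational.

Nor can (iii) simply be read off from character tables. The centraliser $13\times L_3(3)$ of $g=13+$ has quartic irrationalities on elements $h\in L_3(3)$ of order $13$ \cite{IT2}. This case can be checked directly. The group $\langle g,h\rangle$ lies in a Sylow subgroup $13^{1+2}$, whose centre is non-Fricke, so exactly $13$ of its $14$ subgroups of order $13$ are Fricke. No element of order $13$ is anomalous, so we may take $L=13$. By Theorem \ref{genus}, $\Gamma$ lies in $PSL(2,\Z)$, and $\Gamma/\Gamma(13)$ permutes the $78$ singular cusps simply transitively. Hence $\Gamma$ is conjugate to $\Gamma_0(13)$, and up to a root of unity the GMF is a translate of the rational series $T_{13-}(\tau/13)$.

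\subsection{Consequences for Rational GMFs}

The groups $25-$, $49+$ and $50+50$ pass the consistency conditions of \cite{IT1}, where they are excluded by character calculations (Tables 3 and 12). There is a uniform reason for their absence.

\begin{cor}
The fixing group of $Z(g,h;5\tau)$ is never $25-$ or $50+50$, and that of $Z(g,h;7\tau)$ is never $49+$.
\end{cor}

\textbf{Proof.} We have shown that $\Gamma$ identifies $X\infty$ with $X\delta_s\infty$ for every $X\in\SL$. Let $p=5$ or $7$ as appropriate, and take $L$ divisible by $2p$. Then $\Gamma$ identifies the cusp $1/1$ with a cusp $a/c$ such that $a\equiv c\equiv2$ mod $p$ and $c$ is odd.

For $25-$, the group $\Gamma$ preserves $ac$ modulo $5$. For $49+$ it preserves $\pm ac$ modulo $7$. For $50+50$, the elements which preserve the parity of $c$ preserve $ac$ modulo $5$. In each case we have a contradiction. $\qed$

\smallskip
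Ivanov and Tuite conjecture in \cite[Section 3.3]{IT1} that a rational GMF is unchanged when $(g,h)$ is replaced by $(g^a,h^d)$, for $a,d$ prime to the respective orders. They work with lifts having no phase multipliers, so that $Z_{(\lambda,\nu)}$ depends only on $\pi\lambda$ and $\pi\nu$.

\begin{cor}\label{rational}
Take any lifting for which $Z\neq0$ has rational coefficients. Then $Z_{\diag(a,d)}=\psi(a)Z$ for all $a,d\in\Zh^\times$, where either $\psi=1$ or $\psi(a)=(-1)^{(a^2-1)/8}$. In particular the conjecture of \cite{IT1} holds whenever $8\nmid o(g)$.
\end{cor}

\textbf{Proof.} Rationality gives $Z_{\diag(1,d)}=Z$ for all $d$. Composing with $\delta_{1/a}$ shows that $Z_{\diag(a,d)}$ is independent of $d$. It is therefore rational and equal to $e(\varepsilon_a)Z$, so $2\varepsilon_a=0$.

Since the lifting can be normalised, $\varepsilon_a=(1-a^2)\beta$ for some $\beta$. Hence $48\beta=0$, which leaves the two stated possibilities. If $\psi(a)$ depends only on $a$ modulo $o(g)$ and $8\nmid o(g)$, the second is impossible. $\qed$

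\section{Conclusions}

Both of Norton's refinements of Generalised Moonshine hold for every commuting pair in the Monster. The fixing group of each non-constant GMF is determined, through (\ref{S}), by the Fricke elements of $\langle g,h\rangle$ and the phases on their ground states.

Two questions are not settled here. We do not know whether the sign in Corollary \ref{rational} can occur without phase multipliers when $8\mid o(g)$. We have also not addressed Gannon's proposal, recorded in \cite{C4}, that the phases in Theorem \ref{main}(ii) are governed by a single $3$-cocycle on $\M$.

\appendix
\section{Faber Polynomials and Siegel Functions}

For $F(x)=x+\sum_{k\geq1}a_kx^{-k}$, the Faber polynomial $\Phi_n$ is the unique monic polynomial of degree $n$ with $\Phi_n(F(x))=x^n+O(x^{-1})$. For a $q$-series we take $x=q^{-1}$. These polynomials have the generating function
\begin{equation}\label{faber}
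F(1/y)-c=y^{-1}\exp\Big(-\sum_{n\geq1}\Phi_n(c)\frac{y^n}{n}\Big).
\end{equation}

For a non-zero row vector $\alpha=(a,a')\in(\Q/\Z)^2$, with $0\leq a<1$, put
\[
g_\alpha(z)=e\Big(\frac z2\big(a^2-a+\tfrac16\big)\Big)\prod_{0\leq j\in a+\Z}\big(1-e(jz+a')\big)\prod_{0<j\in-a+\Z}\big(1-e(jz-a')\big).
\]
Up to a root of unity this is the Siegel function of \cite[Chapter 2, \S1]{KL}. For each $\gamma\in\SL$ there is a root of unity $\zeta$ with
\begin{equation}\label{siegel}
g_\alpha(\gamma z)=\zeta\,g_{\alpha\gamma}(z).
\end{equation}
The leading coefficient of $g_\alpha$ is $1$ if $a\neq0$, and $1-e(a')$ if $a=0$.

\end{document}
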